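\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\precprec}{\prec\mathrel{\mkern-5mu}\prec}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\renewcommand{\d}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Primes of the form $a^2+b^2+1$ with $b$ in a thin set}
\author{Claude}
\date{Autonomous unpublished manuscript}

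\begin{document}
\begin{abstract}
We show that, for some $\delta>0$, there are infinitely many primes $a^2+b^2+1$ with $b$ in any given set having $B^{1-\delta}$ elements up to $B$. As a consequence, a thin polynomial which factors over no number field takes infinitely many prime values. Both results come from a lower bound of the right order for the number of primes $a^2+b^2+1\le X$, valid for each $b\le X^{1/2-\nu}$ outside a power-saving exceptional set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Not one of the polynomials $a^2+h$ is known to take infinitely many prime values. Results become available once $h$ may run through a set $\mathcal H$. The difficulty changes abruptly at $\#\mathcal H=X^{1/2}$, since for smaller sets the integers $a^2+h\le X$ have density zero.

Write $\rho_h(d)$ for the number of roots of $a^2+h$ modulo $d$, and put $\mathfrak S_h=\prod_p\frac{1-\rho_h(p)/p}{1-1/p}$. Baier and Zhao \cite{BZ} obtained the expected number $\mathfrak S_hX^{1/2}/\log X$ of primes $a^2+h\le X$ for almost all $h\le X^{1/2+\eps}$. Grimmelt, Merikoski, Pandey, and Pascadi \cite{GMPP} recently crossed the threshold, with a lower bound for almost all $h\le X^{2/5}$. Their method needs $\mathcal H$ to be a nearly dense subset of an interval. For sets which are spread out, one can only appeal to bounds for the exceptional set. In the parallel problem of a prime plus a square, Pintz and Alth\"ofer \cite{PA} bound this set by $X^{11/20+\eps}$, and the classical method stops at $X^{1/2}$ even under the Generalized Riemann Hypothesis.

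Our main theorem crosses the threshold for the shifts $h=b^2+c$, which are as widely spaced as the squares.

\begin{theorem}\label{thm:main}
There is a constant $\nu_0>0$ such that for every $\nu\in(0,\nu_0]$ the following holds with some $\delta=\delta(\nu)>0$. Let $c\neq0$ be an integer and let $B=X^{1/2-\nu}$. Then
\[
\#\{a\ge1:\ a^2+b^2+c\le X\text{ is prime}\}\ \ge\ \frac15\,\mathfrak S_{b^2+c}\frac{X^{1/2}}{\log X}
\]
for all but $O_{c,\nu}(B^{1-\delta})$ positive integers $b\le B$.
\end{theorem}

Because of the power saving, $b$ may be confined to a sparse set about which nothing is assumed except its size.

\begin{theorem}\label{thm:sparse}
There is an absolute constant $\delta>0$ with the following property. Let $c\ne0$, and let $\mathcal B$ be a set of positive integers with $\#(\mathcal B\cap[1,B])\ge B^{1-\delta}$ for arbitrarily large $B$. Then there are infinitely many primes $a^2+b^2+c$ with $b\in\mathcal B$.
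\end{theorem}

For instance, $b$ can be a prime, a number $\lfloor n^{1+\delta/2}\rfloor$, or a number missing a digit in a large base. With $b$ unrestricted, primes $a^2+b^2+c$ go back to Linnik's dispersion method \cite{Br}; see also \cite{Iw,JLL}. For $c=0$, sets of density $(\log B)^{-C}$ were treated by Fouvry and Iwaniec \cite{FoI}, and sets of density $B^{-\delta}$ by Merikoski \cite{Msparse}. Both proofs start from the factorization $(a+ib)(a-ib)$, which the shift by $c$ destroys.

Factorization over a number field also underlies the theorems on $x^2+y^4$ \cite{FI}, on $x^3+2y^3$ \cite{HB}, and on incomplete norm forms \cite{May}. Merikoski \cite{Mcubic} has drawn attention to this restriction. He treated $x^2+y^3$ conditionally, and asked about $x^2+h$ with $h$ in a set of size $X^{1/2-\eta}$. Call a polynomial \emph{thin} if, for some $\eta>0$, it takes a value in $[1,X]$ at only $O(X^{1-\eta})$ points with positive integer coordinates.

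\begin{theorem}\label{thm:poly}
Let $c\ne0$ and let $s$ exceed a certain absolute constant. Then
\[
x^2+(y_1\cdots y_s)^2(y_1^2+\cdots+y_s^2)^2+c
\]
is thin and irreducible over $\mathbb C$, and it takes infinitely many prime values at positive integers.
\end{theorem}

To our knowledge this is the first example of its kind. In \cite{GMPP} the polynomial is $n^2+h$, and thinness comes from shortening the range of $h$.

We do not obtain an asymptotic formula. Our $\delta$ is very small, so that $x^2+y^4+1$ remains far out of reach. Two recent results are used as black boxes. One is OpenAI's zero-free half-plane for Dirichlet $L$-functions \cite{OAI}, which we need only to evaluate main terms with a power saving. The other is an estimate of Grimmelt and Merikoski \cite{GMquad}, in the form given in \cite{GMPP}. Both are stated in Section \ref{sec:prelim}.

\subsection{Sketch of the proof}
We sieve the sequence $k=a^2+b^2+c$ for one $b$ at a time, using three kinds of information.
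\begin{itemize}
\item Type I information of level $X^{1/2-\eps}$, with very small primes already removed (Section \ref{sec:typeI}).
\item An upper bound for those $k$ which have a divisor very near $X^{1/2}$ (Section \ref{sec:typeI2}).
\item Type II information for $k=mn$ with $m\asymp X^{1/2+\tau}$, provided that $m$ has a prime factor $p$ such that $p$ or $p^2$ lies between $X^{3\tau}$ and $X^{1/3-26\tau/25}$ (Section \ref{sec:typeII}).
\end{itemize}

The last item is the main new ingredient. The usual Cauchy--Schwarz inequality in $m$ leaves two independent copies of $b$, both with unknown weights. We instead hold $n$ and $b$ fixed and move $a$ along a progression. The same variables are kept outside in \cite{DFI,GMquad} and in the factorable Type I estimate of \cite{GMPP}, where $m$ has a long smooth factor. Here it has none. What we use is that the two resulting values of $m$ have a product of the shape $x^2+y^2+ct^2$, now without any unknown weight on $y$. We regroup the prime factors of this product and apply Cauchy--Schwarz once more. This leads to a lattice point problem in a quaternion algebra, which is solved in Section \ref{sec:sector}.

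The sieve is constructed in Section \ref{sec:sieve}, in the spirit of Harman \cite{Ha} and of Ford and Maynard \cite{FM}. Its losses come mainly from products of three primes and from products of five nearly equal primes.

\section{Set-up and arithmetic information}
\subsection{Notations and parameters}
We fix $c$ and let $X\to\infty$. The notation $f\precprec g$ stands for $|f|\le X^{o(1)}g$. A function of size $S$ is \emph{smooth at scale} $Y$ if its $j$th derivative is $\precprec_jSY^{-j}$ for every $j\ge0$. We write $e_q(x)=e^{2\pi ix/q}$, and $\mathfrak c_q$ is the Ramanujan sum. The letter $W$ denotes a fixed non-negative function in $C_c^\infty(\R)$ with $W\ge1$ on $[-1,1]$. The letter $W_1$ denotes a fixed non-negative function in $C_c^\infty(0,\infty)$ which equals $1$ on a long enough interval.

Let $\eta>0$ be a small absolute constant, let $\nu\le\nu_0=\eta/100$, and let $\eps>0$ be small in terms of $\eta$ and $\nu$. With $C_0$ a large absolute constant, put
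\[
Z=X^{3\eta},\qquad Q_0=X^{\eps/C_0},\qquad R=Q_0^{1/C_0},\qquad J=R^{1/C_0},\qquad \X=BX^{1/2}.
\]
\emph{Almost all} $b$ means all but $O(BJ^{-1/5})$ of the $b\le B$.

Throughout, $h=b^2+c$ and $\chi_h=(\frac{-4h}{\cdot})$, so that $\rho_h(p)=1+\chi_h(p)$. We call $h$ \emph{regular} if $h>0$ and its largest square divisor $h_\square$ is at most $X^\eps$. By Estermann's argument \cite{Es}, only $\precprec BX^{-\eps/2}+B^{2/3}$ values of $b$ give an irregular $h$. Also, by the divisor bound,
\begin{equation}\label{eq:squares}
\#\{(a,b):\ a^2+h\le X,\ p^2\mid a^2+h\text{ for some }p\ge X^{2\eta}\}\precprec X^{1-2\eta}\le\X/J .
\end{equation}
Hence repeated large prime factors can be ignored for almost all $b$.

\subsection{The sequence and its model}
Fix $\psi\in C_c^\infty(0,1)$ with $0\le\psi\le1$ and $\int_0^\infty\psi(u^2)\d u>0.9$. Put
\[
A_h(d)=\sum_{\substack{a\ge1\\ d\mid a^2+h}}\psi\Big(\frac{a^2+h}X\Big),\qquad Y_h=\int_0^\infty\psi\Big(\frac{a^2+h}X\Big)\d a .
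\]
An integer is \emph{rough} if it has no prime factor below $Z$. A \emph{partition} is a multiset $\x$ of real numbers $\ge3\eta$ with sum $1$. A rough $k\le X$ defines the partition $\x(k)$ with parts $\log p/\log k$, where $p$ runs through the prime factors of $k$. For a function $F$ on partitions we set
\begin{align*}
\A_h(F)&=\frac{\log X}{\mathfrak S_hY_h}\sum_{\substack{a\ge1\\ k=a^2+h\text{ rough}}}\psi(k/X)F(\x(k)),\\
\M(F)&=\sum_{j\ge1}\frac1{j!}\int_{\substack{x_1+\cdots+x_j=1\\x_i\ge3\eta}}F(\x)\frac{\d x_1\cdots\d x_{j-1}}{x_1\cdots x_j}.
\end{align*}
The partition with one part corresponds to the primes, and it has mass $1$ in the model $\M$. A \emph{step function} is a linear combination of indicator functions of polytopes.

\subsection{Arithmetic information}
For a function $g$ on multisets, let $(1*g)(\x)=\sum_Ig((x_i)_{i\in I})$, where $I$ runs through all sets of indices.

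\begin{proposition}[Type I information]\label{prop:I}
Let $g$ be a fixed step function with $|g|\le10$, supported on multisets with sum at most $1/2-\eps$. Then for almost all $b$
\[
\A_h(1*g)=\M(1*g)+O(\eta).
\]
\end{proposition}

\begin{proposition}[Type $\mathrm I_2$ information]\label{prop:I2}
Let $\mathcal T$ be the set of partitions with a subsum in $[1/2-\eps,1/2+\eps]$. Then $\A_h(\one_{\mathcal T})\ll\eps\nu^{-2}$ for all regular $h$.
\end{proposition}

Let $\mathcal G$ be the set of partitions which contain a submultiset with the following three properties. Its sum is $1/2+\tau$ with $\tau\ge\eps$. All its parts are at least $\tau+\eta$. One of its parts $x$ satisfies
\begin{equation}\label{eq:window}
3\tau+\eta\le\iota x\le\tfrac13-\tfrac{26}{25}\tau-\eta\qquad\text{with }\iota=1\text{ or }\iota=2 .
\end{equation}

\begin{proposition}[Type II information]\label{prop:II}
Let $F$ be a fixed step function supported on $\mathcal G$. Then $\A_h(F)=\M(F)+o(1)$ for almost all $b$.
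\end{proposition}

Our sequence is non-negative, so step functions can be squeezed between smooth ones. It therefore suffices to prove Propositions \ref{prop:I} and \ref{prop:II} for smooth $g$ and $F$ with slightly larger supports. To allow for this, we halve the margins $\eta$ and $\eps$ in the proofs.

\subsection{Sketch of Type II treatment}
In this sketch we ignore main terms and take $B=X^{1/2}$. Let $m\asymp M=X^{1/2}T$. If $mn=a^2+b^2+c$, then replacing $a$ by $a+nt$ replaces $m$ by $m'=m+2at+nt^2$, and
\begin{equation}\label{eq:identity}
mm'=(m+at)^2+(bt)^2+ct^2 .
\end{equation}
By van der Corput's inequality it is enough to treat very small $t$, say $t=1$. We must then beat the trivial bound $M^2/T^2$ for
\[
\sum_{|m'/m-1|\ll1/T}\overline{\alpha(m)}\alpha(m')r(mm').
\]
Here $r(k)$ counts the Gaussian integers of norm $k-c$ in a sector of angle $1/T$.

Write $mm'=dl$, where $d\asymp D$ is a prime factor of $m$, or the product of a prime factor of $m$ and one of $m'$. The condition on $m'/m$ sorts the $d$ into $T$ classes. We apply Cauchy--Schwarz and sum over all $l$ in each class, which costs a factor $T$. The diagonal is acceptable if $D>T^3$.

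Off the diagonal we need $\sum_lr(d_1l)r(d_2l)$ with relative error less than $1/T$. This sum counts points on a quadric which is a principal homogeneous space for an arithmetic group of covolume about $D^2$. Spectral theory gives the relative error $T(D^{3/2}/M)^{25/32}$, and this is the source of the upper limit in \eqref{eq:window}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Characters}
By \cite[Theorem 1.1]{OAI}, no Dirichlet $L$-function vanishes in $\Re s>7/8$. Littlewood's argument then bounds $L$, $1/L$ and $L'/L$ by an arbitrarily small power of the analytic conductor, in any smaller half-plane and away from the pole. Shifting contours gives the next lemma.

\begin{lemma}\label{lem:qrh}
Let $\chi$ be a character of modulus at most $X^2$, let $|u|\le X$, and let $\phi$ be of size $1$, supported on $y\asymp P$, and smooth at scale $P$. Then, for $X^\eta\le P\le X$,
\[
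\sum_p\chi(p)p^{iu}\phi(p)=\one_{\chi=\chi_0}\int y^{iu}\phi(y)\frac{\d y}{\log y}+O(P^{7/8}X^{o(1)}).
\]
For $0<h\le X$ we have $\mathfrak S_h=X^{o(1)}$, and $L(s,\chi_h)\precprec|s|$ in $\Re s\ge9/10$. If $y$ exceeds a fixed power of $X$, then
\[
\sum_{p>y}\frac{\chi_h(p)}p\ll y^{-1/9},\qquad\sum_{q\le y}\frac{\mu(q)\chi_h(q)}{\varphi(q)}=\mathfrak S_h+O(y^{-1/9}).
\]
\end{lemma}

\subsection{Quadratic congruences}
The following bound comes from the evaluation of Gauss sums and Weil's bound for Kloosterman sums; see \cite{BBD,To}.

\begin{lemma}\label{lem:weil}
For all integers $q\ge1$ and $n,\ell_1,\ell_2$,
\[
\sum_{\substack{x,y\ (\mathrm{mod}\ q)\\x^2+y^2\equiv n\ (\mathrm{mod}\ q)}}e_q(\ell_1x+\ell_2y)\ll q^{1/2+o(1)}(q,\ell_1,\ell_2)^{1/2}(q,n)^{1/2}.
\]
\end{lemma}

The next lemma is a weakened form of \cite[Theorem 6.1]{GMPP}, which extends \cite[Theorem 1.4]{GMquad} to $h$ that are not square-free.

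\begin{lemma}\label{lem:GM}
Let $1\le h\le X$ and $1\le d\le X^{1/4}\le K\le X$. Let $\phi$ be a fixed smooth function supported in $[1,2]$. Then
\[
\sum_{d\mid n}\phi\Big(\frac nK\Big)\Big(A_h(n)-\frac{\rho_h(n)}nY_h\Big)\precprec h_\square\,d\,X^{3/8}h^{1/8}.
\]
\end{lemma}

\section{Proof of Proposition \ref{prop:I}}\label{sec:typeI}
Let $\lambda_d$ be the upper or lower beta-sieve weights of dimension $2$ and level $E=X^{1/100}$ for the primes below $Z$ \cite[Chapter 6]{ODC}. They do not depend on $h$. Put
\[
\theta(a,b)=\sum_d\lambda_d\Big(\one_{d\mid a^2+h}-\frac{\rho_h(d)}d\Big)\precprec1 .
\]
In this section $n$ runs through square-free rough numbers up to $X^{1/2-\eps/2}$. We first show that
\begin{equation}\label{eq:Iclaim}
S:=\sum_{b\le B}\sum_n\bigg|\sum_{\substack{a\ge1\\n\mid a^2+h}}\psi\Big(\frac{a^2+h}X\Big)\theta(a,b)\bigg|\precprec\X J^{-1/2}.
\end{equation}

There are $\precprec\X$ triples $(a,b,n)$. Replace $a$ by $a+nt$ and average over $t\le J$. This changes $\psi$ by $O(JX^{-\eps/2})$, so by Cauchy--Schwarz
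\[
S^2\precprec\frac{\X^2}J+\X\sum_n\sum_{\substack{a,b\in\Z\\n\mid a^2+b^2+c}}W\Big(\frac a{X^{1/2}}\Big)W\Big(\frac bB\Big)\bigg|\frac1J\sum_{t\le J}\theta(a+nt,b)\bigg|^2 .
\]
Expand the square. The term indexed by $d_1,d_2,t_1,t_2$ is a bounded function of $(a,b)$ modulo $f=[d_1,d_2]$, and $(f,n)=1$. In each residue class modulo $f$ we apply Poisson summation modulo $nf$.

The non-zero frequencies have size $\precprec nf/B$. By Lemma \ref{lem:weil} they contribute $\precprec X^{1/4+2\nu}f^{1/2}$ for each class. Their total is $\precprec X^{3/4+2\nu}E^7\le\X/J$.

The zero frequency gives all classes the same weight, and the total weight is $\precprec\X/n$. For fixed $b$, the mean of our term over $a$ modulo $f$ is $C(n(t_2-t_1))$, where
\[
C(v)=\frac1f\#\{a\ (\mathrm{mod}\ f):\ d_1\mid a^2+h,\ d_2\mid(a+v)^2+h\}-\frac{\rho_h(d_1)\rho_h(d_2)}{d_1d_2}.
\]
This function has period $(d_1,d_2)$ and mean zero, and its first term is non-negative. So the sum of $|C|$ over a period is $\precprec(d_1,d_2)/(d_1d_2)$. The same bound holds for $\sum_{t_2\le J}C(n(t_2-t_1))$, because complete periods contribute nothing. Since $\sum_{d_1,d_2\le E}(d_1,d_2)/(d_1d_2)\precprec1$, we obtain \eqref{eq:Iclaim}.

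By Poisson summation, $A_h(n)=\rho_h(n)Y_h/n$ up to a negligible error. By the fundamental lemma and Lemma \ref{lem:qrh},
\[
\sum_d\lambda_d\frac{\rho_h(d)}d=\big(1+O(e^{-1/(300\eta)})\big)\,\mathfrak S_h\frac{e^{-\gamma}}{\log Z},
\]
where $\gamma$ is Euler's constant. We use the two sets of weights to count the rough multiples of each $n$. In view of \eqref{eq:squares} and \eqref{eq:Iclaim}, for almost all $b$ this gives
\[
\A_h(1*g)=\frac{e^{-\gamma}}{3\eta}\sum_n\frac{\rho_h(n)}n\,g\Big(\Big(\frac{\log p}{\log X}\Big)_{p\mid n}\Big)+O(\eta^{-3}e^{-1/(300\eta)}).
\]
Lemma \ref{lem:qrh} allows us to replace $\rho_h(n)$ by $1$. Applied to the sequence of all integers, the fundamental lemma and the prime number theorem give the resulting formula for $\M(1*g)$ as well. \qed

\section{Proof of Proposition \ref{prop:I2}}\label{sec:typeI2}
Let $w\ge0$ be a sum of $O(\eps\log X)$ smooth dyadic bumps, with $w\ge1$ on $[X^{1/2-2\eps},X^{1/2+2\eps}]$. We apply an upper bound sieve of level $E=X^{\nu/100}$ to the numbers $k=a^2+h$, weighted by $\psi(k/X)\sum_{\ell\mid k}w(\ell)$. For square-free $d\le E$, the multiples of $d$ have total weight
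\[
\sum_\ell w(\ell)A_h([\ell,d])=\sum_{d_1d_2=d}\ \sum_{f\mid d_2}\mu(f)\sum_{df\mid n}w(n/d_2)A_h(n).
\]
By Lemma \ref{lem:GM} this equals $Y_h\sum_\ell w(\ell)\rho_h([\ell,d])/[\ell,d]$, with an error $\precprec E^2X^{1/2+\eps-\nu/4}$. The sum of these errors over $d$ is $O(X^{1/2-\nu/5})$.

Put $L_p(s)=\sum_{j\ge0}\rho_h(p^j)p^{-j(1+s)}$. The series $\sum_\ell\rho_h([\ell,d])[\ell,d]^{-1}\ell^{-s}$ has the Euler factor $L_p(s)$ for $p\nmid d$, and $L_p(s)-1+\rho_h(p)/p$ for $p\mid d$. Using $\rho_h(p^j)\le4p^{\lfloor j/2\rfloor}$ for $p\mid2h$, we see that the series is $\zeta(1+s)L(1+s,\chi_h)$ times a function which is holomorphic and $\precprec1$ in $\Re s\ge-1/10$. Hence
\[
\sum_\ell w(\ell)\frac{\rho_h([\ell,d])}{[\ell,d]}=\gamma(d)\prod_p\Big(1-\frac1p\Big)L_p(0)\int w(y)\frac{\d y}y+O(X^{-1/25}),
\]
where $\gamma$ is multiplicative and $1-\gamma(p)=(1-\rho_h(p)/p)/L_p(0)$.

We have $(1-\gamma(p))^{-1}=1+O(1/p)$ uniformly, so the sieve has bounded dimension. By Lemma \ref{lem:qrh}, the $k$ without prime factors below $E$ have total weight
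\[
\ll Y_h\,\eps\log X\prod_{p<E}\Big(1-\frac1p\Big)\Big(1-\frac{\rho_h(p)}p\Big)\ll\frac\eps{\nu^2}\,\frac{\mathfrak S_hY_h}{\log X}.
\]
Every rough $k\asymp X$ with $\x(k)\in\mathcal T$ has weight at least $\psi(k/X)$. \qed

\section{Sums of two squares in narrow sectors}\label{sec:sector}
\subsection{A lattice point estimate}
Let $G=\mathrm{SL}_2(\R)$, let $\Gamma\subset G$ be a lattice, and let $\mathcal S$ be a finite union of cosets $\Gamma g$. With $C$ a large absolute constant, put
\[
\K(\mathcal S,U)=\sum_{s\in\Gamma\backslash\mathcal S}\ \sum_{\substack{s'\in\mathcal S\\\|s^{-1}s'\|\le CU}}\frac1{\|s^{-1}s'\|}.
\]
The shape of the next lemma, and the idea of absorbing exceptional eigenvalues into two such sums, are due to Grimmelt and Merikoski \cite{GMkernel}. We give a proof because our lattices need not lie in $\mathrm{SL}_2(\Z)$.

\begin{lemma}\label{lem:lattice}
Suppose that the non-zero Laplace eigenvalues for $\Gamma$ are at least $1/4-\vartheta^2$, where $0\le\vartheta\le1/4$. Let $A,U_1,U_2\ge2$. Let $f$ be supported on $\|g\|\asymp A$, and suppose that $f$ and each of its iterated derivatives along left and right invariant vector fields is $O(1)$. Then, uniformly in $\Gamma$ and $\mathcal S$,
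\[
\sum_{s\in\mathcal S}f(s)-\frac{\#(\Gamma\backslash\mathcal S)}{\operatorname{vol}(\Gamma\backslash G)}\int_Gf\ll A\log A\,\Big(1+\frac{A^2}{U_1U_2}\Big)^{\vartheta}\K(\Gamma,U_1)^{1/2}\K(\mathcal S,U_2)^{1/2}.
\]
\end{lemma}

\begin{proof}
Apply on each side a parametrix for a high power of an invariant elliptic operator. This writes $f$ as a sum of four convolutions $\phi_1*f_0*\phi_2$, where $\phi_1,\phi_2\in C_c^3(G)$ are fixed and $f_0$ is $f$ or one of its derivatives. In particular $\int|f_0|\ll A^2$. Put
\[
u(x)=\sum_{\gamma\in\Gamma}\overline{\phi_1(\gamma x)},\qquad v(x)=\sum_{s\in\mathcal S}\phi_2(x^{-1}s).
\]
The sum of $\phi_1*f_0*\phi_2$ over $\mathcal S$ is $\int f_0(g)\langle\pi(g)v,u\rangle\d g$, where $\pi$ is right translation on $L^2(\Gamma\backslash G)$. The constant functions give the main term.

Their orthogonal complement is the sum of a tempered part and of complementary series representations. We denote these summands by $\sigma$. Each has a parameter $\vartheta_\sigma\le\vartheta$, with $\vartheta_\sigma=0$ for the tempered part. Between unit vectors of pure weight, a matrix coefficient of $\sigma$ is at most the spherical function of parameter $\vartheta_\sigma$ (see \cite{CHH} for the tempered case). Let $\mathcal N$ be the first order Sobolev norm for the action of $\mathrm{SO}(2)$. Summing over weights, we bound the error by
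\[
A\log A\sum_\sigma A^{2\vartheta_\sigma}\mathcal N(u_\sigma)\mathcal N(v_\sigma).
\]
The function $u$ is of the same form as $v$, with $\Gamma$ in place of $\mathcal S$. By Cauchy--Schwarz it therefore suffices to prove that, for $U\ge2$,
\begin{equation}\label{eq:exc}
\sum_\sigma U^{2\vartheta_\sigma}\mathcal N(v_\sigma)^2\ll\K(\mathcal S,U).
\end{equation}

Let $v_n$ be the component of $v$ of weight $n$. Integration by parts gives
\[
v_n(x)\ll(1+|n|)^{-3}\#\{s\in\mathcal S:\|x^{-1}s\|\ll1\},
\]
and hence $\|v_n\|^2\ll(1+|n|)^{-6}\K(\mathcal S,U)$. This deals with the tempered part, and with the weights $|n|>U$.

For $|n|\le U$ let $\mathsf a=\operatorname{diag}(U^{1/2},U^{-1/2})$ and $v_n^*(x)=\int_{\mathrm{SO}(2)}v_n(xk\mathsf a^{-1})\d k$. A hyperbolic circle of radius $\log U$ has length $\asymp U$, so
\[
v_n^*(x)\ll(1+|n|)^{-3}U^{-1}\#\{s\in\mathcal S:\|x^{-1}s\|^2\ll U\}.
\]
The set of $x\in G$ at which both $s$ and $s'$ are counted has volume $\ll U/\|s^{-1}s'\|$. It is empty unless $\|s^{-1}s'\|\ll U$. Unfolding gives
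\begin{equation}\label{eq:upper}
\|v_n^*\|^2\ll(1+|n|)^{-6}U^{-1}\K(\mathcal S,U).
\end{equation}

For a lower bound, let $\sigma$ be a complementary series, with unit vectors $\mathbf e_n$ of even weight $n$. Put $\varsigma=1/2+\vartheta_\sigma$ and $\varrho=(U-1)/(U+1)$. In the usual model on the circle, $\sigma(\mathsf a)\mathbf e_0$ is the function $(1-\varrho^2)^\varsigma|1-\varrho e^{i\phi}|^{-2\varsigma}$, and $e^{ij\phi}$ has norm $\asymp(1+|j|)^{-\vartheta_\sigma}$. The Taylor coefficients of $(1-y)^{-\varsigma}$ are positive and $\asymp(1+j)^{\varsigma-1}$. Multiplying out, we see that the Fourier coefficients of $\sigma(\mathsf a)\mathbf e_0$ with $|j|\le U$ are $\gg U^{\varsigma-1}$. Therefore
\[
\|v_n^*\|^2\ge\sum_\sigma|\langle v,\mathbf e_n\rangle|^2|\langle\sigma(\mathsf a)\mathbf e_0,\mathbf e_n\rangle|^2\gg\frac1{(1+|n|)U}\sum_\sigma U^{2\vartheta_\sigma}|\langle v,\mathbf e_n\rangle|^2 .
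\]
We compare this with \eqref{eq:upper}, multiply by $1+n^2$, and sum over $n$. This gives \eqref{eq:exc}.
\end{proof}

\subsection{The counting function and its model}
Let $1\le T\le X^{1/12}$, let $1\le t\le J$ be an integer, and let $z_0\in\Z[i]$. Put
\[
M=X^{1/2}T,\qquad\Omega=\frac M{tB}=\frac{TX^\nu}t,\qquad Q=TX^{\eta/4},\qquad\kappa=ct^2,\qquad L=t^2 .
\]
In the rest of this section, and from Section \ref{sec:second} to the end of Section \ref{sec:typeII}, the symbol $\precprec$ may also hide a bounded power of $J$.

For $k\asymp M^2$ define
\[
r(k)=\sum_{\substack{z\equiv z_0\ (\mathrm{mod}\ L)\\|z|^2+\kappa=k,\ \Re z>0}}W\Big(\frac{\Im z}{tB}\Big),\qquad\mathfrak J(k)=\int\frac{W(y/tB)}{2\sqrt{k-\kappa-y^2}}\d y .
\]
The density $\mathfrak J$ has size $1/\Omega$ and is smooth at scale $M^2$. For $Y\le Q$, the major arc model of length $Y$ is $r_Y(k)=\mathfrak J(k)\sum_{q\le Y}s_q(k)$, where
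\[
s_q(k)=\sum_{u\ (\mathrm{mod}\ q)^\times}G(u,q)e_q(-uk),\qquad G(u,q)=\frac1{(qL)^2}\sum_{\substack{z\ (\mathrm{mod}\ qL)\\z\equiv z_0\ (\mathrm{mod}\ L)}}e_q\big(u(|z|^2+\kappa)\big).
\]
For $(q,d_1d_2)=1$ we also put
\[
\sigma_q(d_1,d_2)=\sum_{u\ (\mathrm{mod}\ q)^\times}G(ud_2,q)\overline{G(ud_1,q)}.
\]

Write $q=q_0q_1$ with $q_0\mid(2\kappa)^\infty$ and $(q_1,2\kappa)=1$. There are $\precprec1$ possible $q_0$ below any fixed power of $X$. For $(u,q)=1$, the standard results on Gauss sums give $|G(u,q)|\le2/q$ and
\[
G(u,q)=G(u\overline{q_1},q_0)\Big(\frac{-1}{q_1}\Big)\frac{e_{q_1}(u\overline{q_0}\kappa)}{q_1}.
\]
It follows that
\begin{equation}\label{eq:local}
s_q(k)\ll\frac{(q_1,k-\kappa)}{q_1},\qquad\sigma_q(d_1,d_2)\ll\frac{(q_1,d_1-d_2)}{q_0q_1^2}.
\end{equation}
In particular, for distinct $d_1,d_2\le X$,
\begin{equation}\label{eq:tail}
r_Y(k)\precprec\frac1\Omega,\qquad\sum_{\substack{q>Y\\(q,d_1d_2)=1}}|\sigma_q(d_1,d_2)|\precprec\frac1Y .
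\end{equation}
Put $r^\flat=r-r_Q$. Since $r(k)\precprec1$, we have
\begin{equation}\label{eq:L2}
\sum_{k\asymp M^2}\big(r(k)+|r^\flat(k)|^2\big)\precprec M^2/\Omega .
\end{equation}

\subsection{The shifted convolution}
\begin{proposition}\label{prop:shift}
Let $TX^{\eta/2}\le D\le X^{1/3-\eta/2}T^{-26/25}$ and $w(l)=W_1(lD/M^2)$. Let $d_1,d_2\asymp D$ be coprime and free of prime factors $\le Q$. Then
\[
\sum_lw(l)r(d_1l)r(d_2l)\precprec\frac{M^2}{D\Omega^2},\qquad\sum_lw(l)r^\flat(d_1l)r^\flat(d_2l)\precprec\frac{M^2}{D\Omega^2Q}.
\]
\end{proposition}

\begin{proof}
Let $\sigma_\infty=\int w(l)\mathfrak J(d_1l)\mathfrak J(d_2l)\d l\ll M^2/(D\Omega^2)$. Expanding the second sum gives four sums, the first of which is the first sum of the proposition. It suffices to show that each of them equals
\begin{equation}\label{eq:common}
\sigma_\infty\sum_{q\le Q}\sigma_q(d_1,d_2),
\end{equation}
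with an error $\precprec M^2/(D\Omega^2Q)$.

\textbf{Terms involving the model.} For $r_Q\cdot r_Q$ we apply Poisson summation in $l$. The surviving pairs of fractions satisfy $u_1d_1/q\equiv u_2d_2/q'\pmod1$. So $q=q'$, and we get \eqref{eq:common}.

For $r\cdot r_Q$ we apply Poisson summation in $z$ modulo $d_1qL$. This modulus is at most $X^{2/5}$, and the weight is smooth at scale $B$, so only the zero frequency remains. The result is \eqref{eq:common} multiplied by
\[
\lambda(d_1)=\frac{\#\{z\ (\mathrm{mod}\ d_1):|z|^2\equiv-\kappa\}}{d_1}=\prod_{p\mid d_1}\Big(1-\Big(\frac{-1}p\Big)\frac1p\Big)=1+O(1/Q).
\]
The term $r_Q\cdot r$ is symmetric.

\textbf{The group.} Order $d_1,d_2$ so that $\Delta=\kappa(d_1-d_2)>0$, and put $n=d_1d_2$. Then $(\Delta,n)=1$. Since $d_1$ and $d_2$ are coprime, the term $r\cdot r$ counts the pairs $\mathbf z=(z_1,z_2)\in\Z[i]^2$ with
\begin{equation}\label{eq:quadric}
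d_2|z_1|^2-d_1|z_2|^2=\Delta,\qquad z_1\equiv z_2\equiv z_0\pmod L .
\end{equation}
For $|\alpha|^2-|\beta|^2=1$, let $[\alpha,\beta]\in G$ be the matrix of the real linear map $\zeta\mapsto\alpha\zeta+\overline{\beta\zeta}$, that is,
\[
[\alpha,\beta]=\begin{pmatrix}\Re(\alpha+\beta)&-\Im(\alpha+\beta)\\\Im(\alpha-\beta)&\Re(\alpha-\beta)\end{pmatrix}.
\]
The map $\mathbf z\mapsto g_{\mathbf z}=[z_1\sqrt{d_2/\Delta},\,z_2\sqrt{d_1/\Delta}]$ identifies the real quadric with $G$.

The matrices in $\mathrm{SL}_2(\Z[i])$ which preserve the Hermitian form in \eqref{eq:quadric} make up the group
\[
\Gamma_1=\Big\{\begin{pmatrix}u&d_1\bar v\\d_2v&\bar u\end{pmatrix}:\ u,v\in\Z[i],\ |u|^2-n|v|^2=1\Big\}.
\]
Such a matrix acts on $g_{\mathbf z}$ as left multiplication by $[u,v\sqrt n]$. Let $\Gamma_L$ be the subgroup where $u-1\equiv v\equiv0\pmod L$. It has index at most $L^4$ and preserves \eqref{eq:quadric}. It is a congruence subgroup of the norm one group of the quaternion algebra $(-1,n)_{\mathbb Q}$. By the Jacquet--Langlands correspondence \cite{JL} and the Kim--Sarnak bound \cite{KS}, we may take $\vartheta=7/64$.

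Let $\mathsf a=\operatorname{diag}(\Omega^{1/2},\Omega^{-1/2})$. We apply Lemma \ref{lem:lattice} with
\[
\Gamma=\mathsf a^{-1}\Gamma_L\mathsf a,\qquad\mathcal S=\{\mathsf a^{-1}g_{\mathbf z}\mathsf a^{-1}:\mathbf z\text{ satisfies }\eqref{eq:quadric}\},\qquad A=\frac M\Omega\sqrt{\frac D\Delta}.
\]
On the support of our weight, $g_{\mathbf z}=[\alpha,\beta]$ has $\Re\alpha,\Re\beta\asymp A\Omega$ and $\Im\alpha,\Im\beta\ll A$. So the corresponding $s\in G$ has $s_{11}\asymp A$ and $s_{12},s_{21}\ll A$. The determinant then gives $s_{22}\ll A$. The quantities $\Re z_j/M$ and $\Im z_j/(tB)$ are linear forms in the entries of $s/A$, with bounded coefficients. Hence the weight is a function $f(s)$ of the kind allowed in the lemma.

\textbf{The main term.} We identify it by Siegel's mass formula. An indefinite quaternary form represents every non-zero rational number. So the quadric is isomorphic over $\mathbb Q$ to the norm one group, and its Leray form is invariant. This group has strong approximation and Tamagawa number $1$ \cite{We}. For the Leray measure, it follows that $\#(\Gamma\backslash\mathcal S)/\operatorname{vol}(\Gamma\backslash G)$ is the product of the $p$-adic densities of \eqref{eq:quadric}. For the same measure, $\int f=\sigma_\infty$.

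The density at a prime $p\mid n$ is $\lambda(p)$. The other primes together contribute $\sum_{(q,n)=1}\sigma_q(d_1,d_2)$. By \eqref{eq:tail}, the main term agrees with \eqref{eq:common} to the required accuracy.

\textbf{The sums $\K$.} If $\|\mathsf a^{\pm1}[\alpha,\beta]\mathsf a^{\mp1}\|\ll U$, then $\Re\beta\ll U$ and $\Im\beta\ll U\Omega$. For an element of $\Gamma_1$ this leaves $\ll(U\Omega/D)(1+U/D)$ non-zero values of $v$, and each $v$ allows $\precprec1$ values of $u$. Summing dyadically and using $\Omega\le D$, we get
\begin{equation}\label{eq:K1}
\K(\Gamma,U)\precprec1+U\Omega/D^2 .
\end{equation}

For two solutions of \eqref{eq:quadric} we have $g_{\mathbf z}^{-1}g_{\mathbf z'}=[u/\Delta,\,v\sqrt n/\Delta]$, where
\[
u=d_2\bar z_1z_1'-d_1\bar z_2z_2',\qquad v=z_1z_2'-z_2z_1',\qquad|u|^2-n|v|^2=\Delta^2 .
\]
For fixed $\mathbf z$, the linear map $\mathbf z'\mapsto(u,v)$ has determinant $\Delta$ and sends $\mathbf z$ to $(\Delta,0)$. It pulls back $|u|^2-n|v|^2$ to $\Delta$ times our Hermitian form. Let $\Lambda_{\mathbf z}$ be the image of $\Z[i]^2$. If two solutions have the same image, the quotient of their maps lies in $\Gamma_1$ and takes one solution to the other. So $\Lambda_{\mathbf z}$ determines the $\Gamma_1$-orbit of $\mathbf z$.

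Choose a $\Z[i]$-basis $(\Delta/\beta,0)$, $(\mu,\beta)$ of $\Lambda_{\mathbf z}$. The form $u\bar u'-nv\bar v'$ is divisible by $\Delta$ on $\Lambda_{\mathbf z}$. Applied to the basis, this says that $\Delta'=\Delta/|\beta|^2$ is an integer, and that $\mu=\bar\beta\omega$ with $|\omega|^2\equiv n\pmod{\Delta'}$. Thus
\[
\Lambda_{\mathbf z}=\{(\bar\beta u',\beta v'):\ u'\equiv\omega v'\ (\mathrm{mod}\ \Delta')\}.
\]

For $f\mid\Delta'$, a residue class modulo $\Delta'/f$ contains $\precprec f$ admissible $\omega$. Indeed, at each prime dividing $\Delta'$ one coordinate of $\omega$ is a unit, and the other coordinate determines it in at most four ways. Taking $f=\Delta'$, we see that there are $\precprec\Delta$ lattices in all.

Next fix $\beta$ and $(u,v)$, and suppose that $\omega$ and $\xi\omega$ both give lattices containing $(u,v)$. Modulo $\Delta'$ we have $\xi\bar\xi\equiv1$ and $(\xi-1)v'\equiv0$. Conjugating the last congruence and multiplying by $\xi$ gives $(\xi-1)\overline{v'}\equiv0$. So $\xi\equiv1$ modulo $\Delta'/(\Delta',2\Re v',2\Im v')$. Hence $(u,v)$ lies in $\precprec(\Delta,\Re v,\Im v)$ of the lattices.

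Each $v$ allows $\precprec1$ values of $u$, so $v=0$ contributes $\precprec\Delta$. The sum of $(\Delta,\Re v,\Im v)$ over $v\ne0$ with $\Re v\ll\Delta U/D$ and $\Im v\ll\Delta U\Omega/D$ is $\precprec(\Delta U\Omega/D)(1+\Delta U/D)$. Summing dyadically, we obtain
\begin{equation}\label{eq:K2}
\K(\mathcal S,U)\precprec\Delta\,(1+\Delta U\Omega/D^2).
\end{equation}

\textbf{The error term.} Take $U_1=D^2/\Omega$ and $U_2=D^2/(\Delta\Omega)$. Both are at least $2$, and $A^2/(U_1U_2)=M^2/D^3\ge1$. By \eqref{eq:K1} and \eqref{eq:K2}, the error in Lemma \ref{lem:lattice} is
\[
\precprec\frac{MD^{1/2}}\Omega\Big(\frac{M^2}{D^3}\Big)^{7/64}=\frac{M^2}{D\Omega^2}\cdot\Omega\Big(\frac{D^{3/2}}M\Big)^{25/32}.
\]
By hypothesis $D^{3/2}/M\le X^{-3\eta/4}T^{-64/25}$. So the last factor is at most $X^{-\eta/2}/T\le1/Q$.
\end{proof}

\section{Proof of Proposition \ref{prop:II}}\label{sec:typeII}
\subsection{Extracting the main term}
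By \eqref{eq:squares} we may sum over ordered tuples of primes. After a partition of unity, we may assume that the number of parts, the submultiset, the part $x$, and the value of $\iota$ are the same throughout the support of $F$. We insert smooth dyadic partitions and separate the variables by Fourier series. Up to a negligible error, our sum becomes a linear combination of sums
\[
\sum_{\substack{a\ge1\\mn=a^2+h}}\alpha(m)\beta(n),\qquad\alpha(m)=\sum_{p_1\cdots p_j=m}\phi_1(p_1)\cdots\phi_j(p_j).
\]
The coefficients do not depend on $h$ and have total size $\precprec1$. Each $\phi_i$ has size $1$, is supported on $y\asymp P_i$, and is smooth at scale $P_i$. The sequence $\beta$ has the same form as $\alpha$, and all primes that occur exceed $X^{2\eta}$. We have $m\asymp M=X^{1/2}T$ and $n\asymp N=X/M$. Moreover $j\ge2$ and, with $P=P_1$ and $D=P^\iota$,
\begin{equation}\label{eq:ranges}
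T\ge X^{\eps/2},\qquad P_i\ge TX^{\eta/2},\qquad T^3X^{\eta/2}\le D\le X^{1/3-\eta/2}T^{-26/25}.
\end{equation}
In particular $T\le X^{1/12}$.

Let $\tilde\alpha$ be the multiplicative convolution on $(0,\infty)$ of the functions $\phi_i(y)/\log y$, and define $\tilde\beta$ likewise. Put
\[
\alpha^\sharp(m)=\tilde\alpha(m)\sum_{q\le R}\frac{\mu(q)}{\varphi(q)}\mathfrak c_q(m),\qquad\alpha^\flat=\alpha-\alpha^\sharp .
\]
Both are $\precprec1$. For square-free $q$, the mean of $\mathfrak c_q(a^2+h)$ over $a$ is $\chi_h(q)$. Let $h$ be regular. Poisson summation in $a$ modulo $nq$, followed by Lemma \ref{lem:qrh}, gives
\begin{align*}
\sum_{\substack{a\ge1\\mn=a^2+h}}\alpha^\sharp(m)\beta(n)&=\sum_{q\le R}\frac{\mu(q)\chi_h(q)}{\varphi(q)}\sum_n\frac{\beta(n)\rho_h(n)}n\int_0^\infty\tilde\alpha\Big(\frac{a^2+h}n\Big)\d a+O(1)\\
&=\mathfrak S_h\int_0^\infty\!\!\int_0^\infty\tilde\beta(y)\tilde\alpha\Big(\frac{a^2+h}y\Big)\frac{\d y}y\d a+O(X^{1/2}/J).
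\end{align*}
These main terms recombine to $(\M(F)+o(1))\mathfrak S_hY_h/\log X$. It remains to prove that
\begin{equation}\label{eq:IIclaim}
S:=\sum_{b\le B}\sum_{n\asymp N}\bigg|\sum_{\substack{a\ge1\\n\mid a^2+h}}\alpha^\flat\Big(\frac{a^2+h}n\Big)\bigg|\precprec\X J^{-1/2}.
\end{equation}

\subsection{First Cauchy--Schwarz}
The inner sum is supported on $a\asymp X^{1/2}$. We replace $a$ by $a+nt$, average over $t\le J$, and apply Cauchy--Schwarz over the $\precprec\X$ triples $(a,b,n)$. This gives
\[
S^2\precprec\frac\X J\sum_{0\le t<J}|\mathcal C_t|,\qquad\mathcal C_t=\sum_{\substack{a\ge1,\ b\in\Z\\mn=a^2+b^2+c}}W\Big(\frac bB\Big)W_1\Big(\frac nN\Big)\overline{\alpha^\flat(m)}\alpha^\flat(m'),
\]
where $m'=m+2at+nt^2$. Since $\mathcal C_0\precprec\X$, it suffices to show that $\mathcal C_t\precprec\X/J$ for $1\le t<J$.

Put $z=m+at+ibt$. By \eqref{eq:identity}, $mm'=|z|^2+\kappa$. Conversely, a solution $(m,m',z)$ of this equation gives a solution of $mn=a^2+b^2+c$ through
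\[
a=\frac{\Re z-m}t,\qquad b=\frac{\Im z}t,\qquad n=\frac{m+m'-2\Re z}{t^2}.
\]
Whether these are integers depends only on the classes of $m,m',z$ modulo $L$. If $m,m'\asymp M$, $\Re z>0$ and $\Im z\ll tB$, then $\Re z=\sqrt{mm'}+O(t^2B^2/M)$. Hence
\[
n=\frac{(\sqrt{m'}-\sqrt m)^2}{t^2}+O(NX^{-2\nu}),\qquad a=\frac{\sqrt m\,(\sqrt{m'}-\sqrt m)}t+O(tN).
\]
At the cost of an error $\precprec\X X^{-2\nu}$, we may therefore replace $\one_{a\ge1}W_1(n/N)$ by $\one_{\Re z>0}V(m,m')$, where
\[
V(m,m')=\one_{m'>m}W_1\Big(\frac mM\Big)W_1\Big(\frac{(\sqrt{m'}-\sqrt m)^2}{t^2N}\Big).
\]
As a function of $\log(m/M)$ and $(T/t)\log(m'/m)$, this weight has bounded support and bounded derivatives.

Fix the classes of $m,m',z$ modulo $L$, the last being $z_0$. With $m,m'$ restricted to their classes, define
\[
\E(f,f';\varrho)=\sum_{m,m'}V(m,m')\overline{f(m)}f'(m')\varrho(mm').
\]
We need to show that $\E(\alpha^\flat,\alpha^\flat;r)\precprec J^{O(1)}\X/R$, which suffices if $C_0$ is large. The left-hand side is the sum of
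\begin{align*}
\E_1&=\E(\alpha,\alpha;r^\flat),&\E_3&=-\E(\alpha,\alpha^\sharp;r-r_{Q_0})-\E(\alpha^\sharp,\alpha^\flat;r-r_{Q_0}),\\
\E_2&=\E(\alpha,\alpha;r_Q-r_{Q_0}),&\E_4&=\E(\alpha^\flat,\alpha^\flat;r_{Q_0}).
\end{align*}
We bound these in turn, noting that $M^2/(T\Omega)=t\X$.

\subsection{Second Cauchy--Schwarz}\label{sec:second}
In $\E_1$ write $m=pl$, where $p\asymp P$ is the first prime in the definition of $\alpha$. If $\iota=2$, write $m'=p'l'$ in the same way. If $\iota=1$, put $p'=1$ and $l'=m'$.

Sort the pairs $(p,p')$ into classes $\mathcal D_i$ according to $i=\lfloor T\log(p'/p)\rfloor$. There are $O(T)$ classes, each of size $O(D/T)$. By the support of $V$, a given pair $(l,l')$ occurs with only $O(t)$ classes. We keep this restriction, and then remove $V$ by Fourier inversion in $\log m$ and $\log m'$, at a bounded cost. Cauchy--Schwarz and the divisor bound for $ll'$ give
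\[
\E_1\precprec\Big(\frac{M^2}D\Big)^{1/2}\mathcal U^{1/2},\qquad\mathcal U=\sum_i\sum_lw(l)\bigg|\sum_{(p,p')\in\mathcal D_i}\xi(p,p')r^\flat(pp'l)\bigg|^2,
\]
for some coefficients with $|\xi|\le1$. Expand the square, and let $d_1,d_2$ be the two values of $pp'$.

By \eqref{eq:L2}, the terms with $d_1=d_2$ contribute $\precprec M^2/\Omega$. By Proposition \ref{prop:shift}, the terms with $(d_1,d_2)=1$ contribute $\precprec DM^2/(T\Omega^2Q)$.

Other terms occur only for $\iota=2$, and have $d_1=p_0p_1$ and $d_2=p_0p_2$. Fix $i$, $p_0$, and the position of $p_0$ in each pair. Then each of $p_1,p_2$ lies in an interval of length $O(P/T)$, and these intervals are disjoint as $i$ varies. Using $xy\le x^2+y^2$, and then merging $p_0$ with $l$, we bound these terms by
\[
\precprec\sum_{|p_1-p_2|\ll P/T}\ \sum_{l\asymp M^2/P}\Big(r(p_1l)+\frac1\Omega\Big)\Big(r(p_2l)+\frac1\Omega\Big)\precprec\frac{M^2}\Omega+\frac{PM^2}{T\Omega^2}.
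\]
The last step uses \eqref{eq:L2} and the first bound of Proposition \ref{prop:shift}, with $P$ in place of $D$.

Altogether, by \eqref{eq:ranges},
\[
\mathcal U\precprec\frac{DM^2}{T^2\Omega^2}\Big(\frac{T^2\Omega}D+\frac TQ+\frac TP\Big)\precprec\frac{DM^2}{T^2\Omega^2}X^{-\eta/4}.
\]
Hence $\E_1\precprec\X X^{-\eta/8}$.

\subsection{Shortening the model}
In $\E_2$ we apply Cauchy--Schwarz with $m'$ outside, drop the congruence condition on $m'$, and expand the square. This gives $\precprec MX^{1/2}$ pairs $m_1,m_2$, and both numbers are coprime to every $q\le Q$. The weight in $m'$ is smooth at scale $X^{1/2}$, while $Q^2\le X^{1/4}$. So Poisson summation bounds the sum over $m'$ by
\[
\precprec\frac{X^{1/2}}{\Omega^2}\sum_{Q_0<q\le Q}|\sigma_q(m_1,m_2)|,
\]
up to a negligible error. The last sum is $\precprec1/Q_0$ if $m_1\ne m_2$, and $\precprec1$ in any case. Therefore $\E_2\precprec MX^{1/2}\Omega^{-1}Q_0^{-1/2}\precprec\X Q_0^{-1/2}$.

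\subsection{The mixed terms}
The two terms of $\E_3$ are treated alike, so we assume that $\alpha^\sharp$ is attached to $m'$. At the cost of a factor $R^{O(1)}$, we may replace it by $\tilde\alpha(m')$ restricted to a class $m_0$ modulo $f$, where $L\mid f$ and $f\le RL$.

Fix $m$, and put $\q=mf$, $k_0=mm_0$, and $\Phi(k)=V(m,k/m)\tilde\alpha(k/m)$. We must estimate
\[
\sum_{k\equiv k_0\ (\mathrm{mod}\ \q)}\Phi(k)\big(r(k)-r_{Q_0}(k)\big).
\]
In the part with $r$, the weight is smooth at scale $X^{1/2}$ in $\Re z$ and at scale $B$ in $\Im z$. Its support has area $\precprec\X$. We detect $z\equiv z_0\pmod L$ by additive characters and apply Poisson summation modulo $\q$.

The non-zero frequencies have size $\precprec R\Omega$, and $(\q,k_0-\kappa)\le f|\kappa|$. By Lemma \ref{lem:weil} they contribute $\precprec R^{O(1)}(M\Omega)^{1/2}$. Their total over $m$ is $\precprec R^{O(1)}X^{11/12+\nu}$.

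The zero frequency is
\[
\frac1\q\int\Phi(k)\mathfrak J(k)\d k\ \sum_{q\mid\q}s_q(k_0).
\]
By Poisson summation in $k$, the part with $r_{Q_0}$ equals the same expression restricted to $q\le Q_0$.

For $q=q_0q_1$ dividing $\q$, the number $(q_1,k_0-\kappa)$ is coprime to $m$, so it divides $f$. Also $q_0\le fm_*$, where $m_*=(m,(2\kappa)^\infty)$. If $q>Q_0$, then \eqref{eq:local} gives $s_q(k_0)\ll f^2m_*/Q_0$. Since $\sum_{m\asymp M}m_*\precprec M$, we conclude that $\E_3\precprec\X R^{O(1)}/Q_0$.

\subsection{Small moduli}
Fix $q\le Q_0$ and put $\q=qL$. For a class $v$ modulo $\q$, define $E(v,u)$ by
\[
\sum_{m\equiv v\ (\mathrm{mod}\ \q)}\alpha^\flat(m)m^{iu}=\frac{\varpi(v)}\q I(u)+E(v,u),
\]
where
\[
I(u)=\int\tilde\alpha(y)y^{iu}\d y,\qquad\varpi(v)=\sum_{\substack{f\mid\q\\f>R}}\frac{\mu(f)}{\varphi(f)}\mathfrak c_f(v).
\]
By Plancherel, $\int|I|^2\precprec M^2$. We claim that
\begin{equation}\label{eq:meansq}
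\int_{|u|\le Q}|E(v,u)|^2\d u\precprec M^2X^{-\eta/8}.
\end{equation}

Without the condition $f>R$, the sum defining $\varpi(v)$ would equal $\one_{(v,\q)=1}\q/\varphi(\q)$. By Poisson summation, $\alpha^\sharp$ accounts for the terms with $f\le R$. So, up to a negligible error, $E(v,u)$ is the mean over the characters $\chi$ modulo $\q$ of
\[
\overline{\chi(v)}\bigg(\prod_{i\le j}\sum_p\chi(p)p^{iu}\phi_i(p)-\prod_{i\le j}\one_{\chi=\chi_0}\int y^{iu}\phi_i(y)\frac{\d y}{\log y}\bigg).
\]
We exchange the factors one at a time. Each resulting term has a factor $\precprec P_i^{7/8}$, by Lemma \ref{lem:qrh}. Since $j\ge2$, it has another factor, of length $P_{i'}\ge Q$. The square of that factor has integral $\precprec P_{i'}^2$, by the mean value theorem for Dirichlet polynomials or by Plancherel. This proves \eqref{eq:meansq}.

By Fourier inversion,
\[
V(m,m')\mathfrak J(mm')=\iint\widehat V(u,u')m^{-iu}m'^{\,iu'}\d u\d u',
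\]
where $\widehat V(u,u')\ll_C\frac t{T\Omega}(1+|u|/T)^{-C}(1+|u-u'|)^{-C}$ for every $C$. We split $m,m'$ into classes modulo $\q$ and use \eqref{eq:meansq}. The contribution of $q$ to $\E_4$ is then
\[
\precprec\X Q_0^{O(1)}X^{-\eta/16}+\frac\X{\q^2}\sum_{v,v'\ (\mathrm{mod}\ \q)}|\varpi(v)\varpi(v')s_q(vv')| .
\]
We have $\varpi\precprec1$, and the mean of $|\varpi|$ is $\precprec1/R$. For each $v$, the mean of $|s_q(vv')|$ over $v'$ is $\precprec1/q_1$, by \eqref{eq:local} and $(q_1,\kappa)=1$. Summing over $q\le Q_0$ gives $\E_4\precprec\X/R$.

All four terms are $\precprec\X/R$. This proves \eqref{eq:IIclaim}, and with it the proposition. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:sieve}
\subsection{Construction of the sieve minorant}
Let $\xi=0.132$. For a multiset $\y$ whose parts are all at least $\xi$, put
\[
g_0(\y)=(-1)^{\#\y}-2\cdot\one_{\y\text{ is a pair from }[0.178,\,0.219]}-4\cdot\one_{\y\text{ is a triple from }[\xi,\,0.171]}.
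\]
For a general $\y$, let $\y^-$ consist of the parts below $\xi$ and $\y^+$ of the others. Define
\[
g(\y)=(-1)^{\#\y^-}g_0(\y^+)\one_{\sum\y\le1/2-\eps},\qquad\m=1*g .
\]
Then $\m\ll_\eta1$, and $\m=1$ on the partition with one part. Let $\mathcal R$ be the set of partitions with at least two parts which lie in neither $\mathcal G$ nor $\mathcal T$.

\begin{proposition}\label{prop:sieve}
If $\eta$ is small enough, then the following hold.
\begin{enumerate}
\item We have $\m\le0$ on $\mathcal R$.
\item We have $\M(\m\one_{\mathcal R})\ge-0.76$.
\end{enumerate}
\end{proposition}

To deduce the theorem, let $\one_{\mathbb P}$ be the indicator of the partition with one part. The first assertion gives $\one_{\mathbb P}\ge\m-\m\one_{\mathcal G}-O_\eta(\one_{\mathcal T})$. Clearly $\M(\one_{\mathcal T})\ll_\eta\eps$. By Propositions \ref{prop:I}, \ref{prop:I2}, and \ref{prop:II}, for almost all $b$ we have
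\[
\A_h(\one_{\mathbb P})\ge1+\M(\m\one_{\mathcal R})-O(\eta)-O_\eta(\eps\nu^{-2})\ge0.23,
\]
once $\eta$ and then $\eps$ are small. Since $Y_h\ge0.9X^{1/2}$, Theorem \ref{thm:main} follows with $B^\delta=J^{1/5}$.

\subsection{Proof of the first part in Proposition \ref{prop:sieve}}
Let $\x\in\mathcal R$. No subsum is within $\eps$ of $1/2$, so the cutoff in $g$ may be read as $\sum\y<1/2$.

Suppose first that the smallest part $x$ is below $\xi$. Pair each submultiset $\y$ not containing this part with $\y\cup\{x\}$. The two terms of $\m(\x)$ cancel unless $\sum\y<1/2<\sum\y+x$. In that case both $\y\cup\{x\}$ and the complement of $\y$ contain $x$ and have sum above $1/2$. Their sums add up to $1+x$, so one of them has sum $1/2+\tau$ with $\eps<\tau\le x/2$. As $x\ge3\eta$ and $2.52\,\xi<1/3$, condition \eqref{eq:window} holds with $\iota=2$, and $\x\in\mathcal G$. This is impossible, so $\m(\x)=0$.

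We may now assume that the parts are $x_1\ge\cdots\ge x_j\ge\xi$, so that $j\le7$. Then
\[
\m=\mathfrak h-2N_2-4N_3,\qquad\mathfrak h(\x)=\sum_{I:\ \sum_{i\in I}x_i<1/2}(-1)^{\#I}.
\]
Here $N_2$ counts the pairs of parts in $[0.178,0.219]$, and $N_3$ counts the triples in $[\xi,0.171]$ with sum below $1/2$.

For even $j$, passing to complements shows that $\mathfrak h=0$. For $j=3$ we have $\mathfrak h=-2\cdot\one_{x_1<1/2}$. For $j=7$ every triple has sum at most $1-4\xi<1/2$, so $\mathfrak h=-20$. For $j=5$ all parts are below $1/2$, and $\mathfrak h$ equals $6$ minus twice the number of pairs with sum above $1/2$. We treat $j=5$ in four cases. In each, the condition that the parts be at least $\tau+\eta$ is clear.

\textbf{Case 1: $x_1+x_2<1/2$.} Here $\mathfrak h=6$. Use the parts $x_3,x_4,x_5$, for which $\tau=1/2-x_1-x_2\le1/10$. Since $x_3\le1/4-\tau/2$, the part $x_3$ satisfies the upper bound in \eqref{eq:window} with $\iota=1$. So it fails the lower bound, that is,
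\[
3x_1+3x_2+x_3<3/2+\eta .
\]
As $x_3\ge(1-x_1-x_2)/3$, this gives $x_2<7/32+\eta$. It also gives $x_1+x_2+x_3<9/14+\eta$, whence $x_4>5/28-\eta$. Thus $x_2,x_3,x_4\in[0.178,0.219]$, and $N_2\ge3$.

\textbf{Case 2: $x_1+x_3<1/2<x_1+x_2$.} Here $\mathfrak h=4$. Put $y=x_4+x_5$, so that $x_3+y<1/2$ and $y<1/3$. Use the parts $x_2,x_4,x_5$, for which $x_2=1/2+\tau-y$ and $2\tau\le y-x_3$. The part $x_2$ must fail \eqref{eq:window} with $\iota=1$.

If it fails the lower bound, then $1/2<y+2\tau+\eta<1-3x_3+\eta$. If it fails the upper bound, then $y<1/6+1.02(y-x_3)+\eta$, so that $1.02x_3<1/6+0.02/3+\eta$. Either way $x_3<0.171$, and $N_3\ge1$.

\textbf{Case 3: $x_1+x_4<1/2<x_1+x_3$.} Here $x_3\le x_2<1/2-2\xi=0.236$. The sums $x_1+x_3$ and $x_2+x_3+x_5$ both exceed $1/2$, by amounts which add up to $x_3-x_4$. For one of them $\tau\le(x_3-\xi)/2$. Then $x_3$ satisfies \eqref{eq:window} with $\iota=1$, so this case does not occur.

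\textbf{Case 4: $x_1+x_4>1/2$.} Here $\mathfrak h=-2\cdot\one_{x_1+x_5>1/2}$.

In all cases $\m\le0$. \qed

\subsection{Proof of the second part in Proposition \ref{prop:sieve}}
We bound the mass of the negative terms in $\m$, on partitions in $\mathcal R$ with all parts at least $\xi$.

\textbf{The terms $N_2$ and $N_3$.} Once some of the parts are fixed, the ways of splitting a remainder $v$ into parts $\ge\xi$ have mass $\omega(v/\xi)/\xi$. Here $\omega$ is Buchstab's function, and $\omega(u)\le0.568$ for $u\ge2$. Hence $2N_2+4N_3$ has mass at most
\[
\frac{0.568}{0.132}\Big(\log^2\frac{0.219}{0.178}+\frac23\log^3\frac{0.171}{0.132}\Big)<0.185+0.050 .
\]

\textbf{Three parts.} Write $x_3=x$ and $x_1=1/2-\tau$, so that $2x-1/2\le\tau\le x/2$. Since $x$ fails \eqref{eq:window}, we have
\[
\tau\ge\min\big(x/3,\ \tfrac{25}{26}(\tfrac13-x)\big)-\eta .
\]
The two expressions in the minimum agree at $x=25/101$. Up to $O(\eta)$, the range $x\le25/101$ has mass at most
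\[
\int_\xi^{25/101}\log\frac{3-2x}{3-4x}\,\frac{\d x}{x(1-x)}\le\int_\xi^{25/101}\frac{2\d x}{(1-x)(3-4x)}=2\log\frac{76\cdot2.472}{203\cdot0.868}<0.129 .
\]
Up to $O(\eta)$, the remaining $(x,\tau)$ lie in the quadrilateral with vertices
\[
\Big(\frac{25}{101},\frac{25}{303}\Big),\quad\Big(\frac{64}{231},\frac{25}{462}\Big),\quad\Big(\frac13,\frac16\Big),\quad\Big(\frac{25}{101},\frac{25}{202}\Big).
\]
Its area is less than $0.00424$. The density $1/(x_1x_2x_3)$ is convex, and it is less than $29.3$ at each vertex. So this region has mass below $0.125$. For small $\eta$, the loss from three parts is at most $2(0.129+0.125)=0.508$.

\textbf{Five parts.} If $\mathfrak h=-2$, then $x_2+x_3+x_4<1/2$. This implies $x_1>1/3$ and $\sum_{i\ge2}(x_i-\xi)<0.139$. The loss is at most
\[
2\cdot\frac{0.139^4}{4!\,4!}\cdot\frac3{\xi^4}<0.013 .
\]

\textbf{Seven parts.} The loss is at most $20(1-7\xi)^6/(6!\,7!\,\xi^7)<0.001$.

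The total is less than $0.235+0.508+0.013+0.001<0.76$. \qed

\section{Proofs of Theorems \ref{thm:sparse} and \ref{thm:poly}}
For Theorem \ref{thm:sparse}, take $\delta=\delta(\nu_0)/2$ and define $X$ by $B=X^{1/2-\nu_0}$. For arbitrarily large $B$, the set $\mathcal B\cap[1,B]$ is larger than the exceptional set in Theorem \ref{thm:main}. So it contains a large $b$ for which there are at least $X^{1/2-o(1)}$ primes $a^2+b^2+c$.

For Theorem \ref{thm:poly}, put $f(\y)=y_1\cdots y_s(y_1^2+\cdots+y_s^2)$, where the $y_i$ are positive integers. We have $f(\y)\ge(y_1\cdots y_s)^{1+2/s}$, and $f(\y)\le B$ whenever all $y_i\le(B/s)^{1/(s+2)}$. So $f(\y)\le B$ has $B^{s/(s+2)+o(1)}$ solutions. It follows that $x^2+f(\y)^2+c\le X$ has $X^{1-1/(s+2)+o(1)}$ solutions, and the polynomial is thin.

If it factored over $\mathbb C$, then $f^2+c$ would be the square of a polynomial $f_1$. But $(f_1-f)(f_1+f)=c\ne0$ forces $f$ to be constant.

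Finally, each $y_i$ divides $f(\y)$, so each value up to $B$ is taken at most $B^{o(1)}$ times. Hence $f$ has $B^{1-2/(s+2)+o(1)}$ distinct values up to $B$. For $s>2/\delta$, Theorem \ref{thm:sparse} applies to the set of these values. \qed

\end{document}
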